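\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{note}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\spn}{\operatorname{span}}

\title{Almost positively curved products of spheres\\ and the deformation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
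For every $n\geq 2$, we construct metrics on $S^n\times S^n$ whose sectional curvature is positive on an open dense set. When $n$ is odd, such a metric can be chosen arbitrarily far, in the bi-Lipschitz sense, from all positively curved metrics. Thus, even on a simply connected closed manifold, almost positive curvature cannot always be perturbed to positive curvature.
\end{abstract}

\section{Introduction}

A non-negatively curved Riemannian manifold has \textit{quasi-positive curvature} if all sectional curvatures are positive at some point, and \textit{almost positive curvature} if such points are dense. Examples go back to Gromoll and Meyer \cite{GM} and to Petersen and Wilhelm \cite{PW}. Wilking \cite{Wi} found almost positively curved examples in arbitrarily high dimensions, and DeVito and West \cite{DW} used his metric to obtain infinitely many more in each dimension $4n-1\geq 11$.

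Much of the interest in these metrics comes from the \textit{deformation problem}: can a metric of quasi-positive, or at least almost positive, curvature be deformed to one of positive curvature? (See \cite{PW,Wi,Zi}.) For Ricci curvature the answer is yes, by an arbitrarily small perturbation \cite{Au,Eh}. For sectional curvature, Wilking \cite{Wi} gave counterexamples such as $\R P^2\times \R P^3$. The obstruction in his examples is carried by the fundamental group, so they leave the simply connected case open.

Recently, several non-negatively curved metrics on simply connected manifolds have been perturbed to positive curvature. Brendle and Hung \cite{BH} did this on $S^2\times S^2$, where Burago and Qiu \cite{BQ} showed that even the round product is a limit of positively curved metrics. Guo, Fang, and Lu \cite{GFL3} showed the same for a Cheeger deformation of the almost positively curved Eschenburg--Kerin metric on the Gromoll--Meyer sphere. Our first theorem shows that there is no general result of this kind.

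\begin{theorem}\label{thm:main}
Let $n\geq 3$ be odd and let $L>1$. There is an almost positively curved metric $g$ on $S^n\times S^n$ such that no Riemannian metric $g'$ with $L^{-2}g\leq g'\leq L^2g$ has positive sectional curvature. In particular, $g$ is not a $C^0$-limit of positively curved metrics.
\end{theorem}

This answers the perturbative form of the deformation problem for simply connected manifolds, in every dimension $4j+2\geq 6$. We stress that it is a statement about metrics. We do not decide whether every simply connected closed manifold of quasi-positive curvature carries some unrelated metric of positive curvature.

The main work lies in finding any almost positively curved metrics on these manifolds. Positive curvature on $S^n\times S^n$ has been obtained for $n=2$ \cite{BH}, $n=3$ \cite{GFL2}, and $n=7$ \cite{Sub}. To our knowledge, not even quasi-positive curvature was known for any other $n$. Our second theorem covers all $n$ and keeps track of symmetries. Given a bilinear form $\Theta:\Lambda^2\R^{n+1}\times\Lambda^3\R^{n+1}\to\R$, define a polynomial on $S^n\times S^n$ by
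$$f_\Theta(x,y)=\langle x,y\rangle^2\,\big|\Theta(x\wedge y,\ x\wedge y\wedge\,\cdot\,)\big|^2.$$

\begin{theorem}\label{thm:main2}
For every $n\geq 2$ and every $\Theta$, there is a non-negatively curved metric on $S^n\times S^n$ with the following properties:
\begin{itemize}
\item all sectional curvatures are positive at each point where $f_\Theta\neq 0$;
\item the stabilizer of $\Theta$ in $O(n+1)$, acting diagonally, acts by isometries.
\end{itemize}
In particular, $S^n\times S^n$ admits an almost positively curved metric for every $n\geq 2$.
\end{theorem}

The proof resembles that of \cite{DW} in outline. We start with a metric given by Wilking's doubling construction, sort its zero-curvature planes into types, and arrange that each type lies over the zero set of a non-zero polynomial. Here there are two types. One occurs only where $\langle x,y\rangle=0$, but the other occurs at every point. We therefore add an explicit polynomial tensor, built from $\Theta$, which removes the latter planes off an algebraic set and creates no negative curvature.

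When $n=2$, the starting metric is that of Cheeger and M\"uter \cite{Ch,Mu}, and the idea of gaining curvature along its flat tori at second order is due to Brendle and Hung \cite{BH}. Our use of the Gauss equation and of a two-scale lower bound (Proposition \ref{prop:lower}) parallels the work of Guo, Fang, and Lu on $S^2\times S^3$ \cite{GFL1}. We use no theorem from these papers. What is new is a perturbation which exists in all dimensions, keeps the curvature exactly non-negative although flat tori survive, and can be made invariant under a circle with no fixed points.

In a closed positively curved manifold of even dimension, every Killing field has a zero \cite{Be}, and orientability implies simple connectivity \cite{Sy}. Also, no positively curved metric on $S^2\times S^2$ has a circle of isometries \cite{HK}. None of these theorems extends to almost positive curvature.

\begin{corollary}\label{cor:sym}
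For odd $n\geq 3$, some almost positively curved metric on $S^n\times S^n$ is invariant under a circle action without fixed points. Every cyclic group of odd order is the fundamental group of a closed orientable almost positively curved $2n$-manifold. In addition, $S^2\times S^2$ has an almost positively curved metric with a non-trivial isometric circle action.
\end{corollary}

Theorem \ref{thm:main} follows by shrinking the orbits of the first of these actions. Every comparable metric then has a locally minimizing closed geodesic, and Synge's argument applies even though the geodesic is contractible.

The article is organized as follows. Section \ref{sec:back} describes the starting metric and records two facts about flat surfaces. Section \ref{sec:zero} classifies the zero-curvature planes. In Section \ref{sec:pert}, we define the perturbation and compute its effect along the flat tori. Section \ref{sec:analysis} completes the proofs of Theorem \ref{thm:main2} and Corollary \ref{cor:sym}, and Section \ref{sec:circle} proves Theorem \ref{thm:main}.

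\section{Background}\label{sec:back}

\subsection{A family of metrics on \texorpdfstring{$S^n\times S^n$}{the product}}

Let $M=S^n\times S^n$, and let $g_0$ be the product of the unit round metrics. We identify $\Lambda^2\R^{n+1}$ with $\mathfrak{so}(n+1)$ by $(a\wedge b)w=\langle a,w\rangle b-\langle b,w\rangle a$, and use the inner product $\langle A,B\rangle=-\frac12\Tr(AB)$. For a tangent vector $(u,v)$ at $(x,y)\in M$, we always write
$$X=x\wedge u,\qquad Y=y\wedge v,\qquad c=\langle x,y\rangle.$$
Metrics and other symmetric two-tensors are regarded as quadratic functions on $TM$. Our sign convention is that $R(U,W,W,U)$ is the sectional curvature of an orthonormal pair.

Identify $T^\ast M$ with $TM$ using $g_0$. For $|s|<1$, let $g_s$ be the metric whose dual metric is
\begin{equation}\label{eqn:dual}
|u|^2+|v|^2+2s\langle X,Y\rangle=(1-s)\big(|u|^2+|v|^2\big)+s|X+Y|^2.
\end{equation}
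The vector which is $g_s$-dual to the covector $(u,v)$ is
$$\Phi_s(u,v)=(u+sYx,\ v+sXy).$$
The diagonal action of $O(n+1)$ and the maps $(x,y)\mapsto(\pm x,\pm y)$ preserve $g_s$.

For $0<s<1$, the right side of \eqref{eqn:dual} exhibits $g_s$ as a Cheeger deformation \cite{Ch}. That is, $g_s$ is the metric induced on the quotient of
$$\big(M,\tfrac{1}{1-s}g_0\big)\times\big(SO(n+1),\tfrac1s\langle\cdot,\cdot\rangle\big)$$
by the diagonal action of $SO(n+1)$. The horizontal lift of $\Phi_s(u,v)$ is $\big((1-s)(u,v),-s(X+Y)\big)$.

\begin{note}
Write $M=G/H$ with $G=SO(n+1)^2$ and $H=SO(n)^2$. Up to scale, $g_s$ is the metric obtained by Wilking's doubling construction \cite{Wi} on $\Delta G\backslash(G\times G)/(\{1\}\times H)$, when the first factor is Cheeger deformed in the direction of $\Delta SO(n+1)$ and the second is bi-invariant.
\end{note}

Let $\cG$ be the Grassmann bundle of two-planes in $TM$. If $\sigma\in\cG$ has $g_0$-orthonormal basis $e_i=(u_i,v_i)$, $i=1,2$, we set
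\begin{align*}
\kappa_s(\sigma)&=R^{g_s}(\Phi_se_1,\Phi_se_2,\Phi_se_2,\Phi_se_1),\\
b(\sigma)&=\tfrac14\big|[X_1+Y_1,X_2+Y_2]\big|^2.
\end{align*}
Thus $\kappa_0=|u_1\wedge u_2|^2+|v_1\wedge v_2|^2$. Riemannian submersions do not decrease the curvature of horizontal planes \cite{On}, so
\begin{equation}\label{eqn:oneill}
\kappa_s\geq(1-s)^3\kappa_0+s^3b\qquad\text{for }0\leq s<1.
\end{equation}

\subsection{Flat surfaces}

By a \textit{flat} we mean a totally geodesic surface whose induced metric has zero curvature. The next two lemmas are standard, and neither assumes a curvature bound.

\begin{lemma}\label{lem:critical}
Each tangent plane of a flat is a zero and a critical point of the sectional curvature, viewed as a function on the Grassmann bundle.
\end{lemma}

\begin{proof}
Let $U,W$ be a local parallel orthonormal frame on the flat. The Gauss and Codazzi equations give $R(U,W)U=R(U,W)W=0$. Hence the sectional curvature vanishes, as does its derivative along the fibers of the Grassmann bundle. For any vector $N$, the second Bianchi identity gives
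$$(\nabla_NR)(U,W,W,U)=-(\nabla_UR)(W,N,W,U)-(\nabla_WR)(N,U,W,U).$$
The one-forms $R(W,\cdot,W,U)$ and $R(\cdot,U,W,U)$ vanish along the flat, and $U,W$ are parallel along it. So the right side is zero.
\end{proof}

\begin{lemma}\label{lem:stay}
Let $\Sigma$ be a flat for $g$, and let $g'$ be another metric. If the function $g'-g$ on $TM$ and its differential vanish at all points of $T\Sigma$, then $\Sigma$ is a flat for $g'$.
\end{lemma}

\begin{proof}
The two metrics agree on $\Sigma$, and their Euler--Lagrange expressions agree along every curve in $\Sigma$. So the geodesics of $\Sigma$ are geodesics of $g'$.
\end{proof}

\section{Zero-curvature planes}\label{sec:zero}

In this section, we find the zero-curvature planes of $g_s$ and bound the curvature of the planes near them.

The zero set of $\kappa_0$ is the submanifold $\cM\subseteq\cG$ of planes $\spn\{(u,0),(0,v)\}$ with $|u|=|v|=1$. Such a plane determines the two-planes $P=\spn\{x,u\}$ and $P'=\spn\{y,v\}$ in $\R^{n+1}$, and it is tangent to the torus $(S^n\cap P)\times(S^n\cap P')$.

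\begin{definition}
A plane in $\cM$, or the corresponding torus, has \textit{type (i)} if $P=P'$ and \textit{type (ii)} if $P\perp P'$. We denote the sets of these planes by $\cZ_1$ and $\cZ_2$, and put $\cZ=\cZ_1\cup\cZ_2$.
\end{definition}

The map sending a plane in $\cM$ to $(P,P')$ is a fiber bundle projection. Hence $\cZ_1$ and $\cZ_2$ are disjoint compact submanifolds. When $n=2$, the second is empty.

\begin{proposition}\label{prop:types}
For $|s|<1$, the tori of both types are flats for $g_s$, and $\Phi_s$ preserves their tangent planes. For $0<s<1$, the zero set of $\kappa_s$ is $\cZ$.
\end{proposition}

\begin{proof}
Let $\tau_P$ be the orthogonal map which is $1$ on $P$ and $-1$ on $P^\perp$. A torus of type (i) is the fixed point set of the isometry $(\tau_P,\tau_P)$. A torus of type (ii) is the common fixed point set of $(\tau_P,-\tau_P)$ and $(-\tau_{P'},\tau_{P'})$. So both are totally geodesic. In angular coordinates on these tori, $\Phi_s$ acts on tangent vectors by $\left[\begin{smallmatrix}1&s\\s&1\end{smallmatrix}\right]$ for type (i) and by the identity for type (ii). The induced metrics therefore have constant coefficients.

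Now let $0<s<1$. By \eqref{eqn:oneill}, a zero of $\kappa_s$ lies in $\cM$ and satisfies $[x\wedge u,y\wedge v]=0$. Then $y\wedge v$ preserves $P$. Its restriction to $P$ is skew, hence invertible or zero. In the first case $P=P'$, and in the second $P\perp P'$.
\end{proof}

At a plane $\spn\{(u,0),(0,v)\}$, the normal space $T\cG/T\cM$ is represented by the variations
\begin{equation}\label{eqn:tilt}
\spn\{(u,\epsilon q_1),(\epsilon q_2,v)\},\qquad q_1\perp P',\quad q_2\perp P.
\end{equation}
We give it the norm $|q|^2=|q_1|^2+|q_2|^2$. Along \eqref{eqn:tilt}, we have $\kappa_0=\epsilon^2|q|^2+O(\epsilon^3)$.

Fix tubular coordinates $(z,p,q)$ around $\cZ$ in which $\cM=\{q=0\}$. Here $z\in\cZ$, $p\in T_z\cM$ is normal to $\cZ$ for some auxiliary metric, and $q$ lies in a complement of $T_z\cM$, with the norm just defined.

\begin{proposition}\label{prop:lower}
There are a tubular neighborhood $\cN$ of $\cZ$ and a constant $\delta>0$ such that, for all sufficiently small $s>0$,
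$$\kappa_s\geq\tfrac{19}{20}|q|^2+\delta s^3|p|^2\ \text{ on }\cN,\qquad\text{and}\qquad\kappa_s\geq\delta s^3\ \text{ on }\cG\setminus\cN.$$
\end{proposition}

\begin{proof}
We first show that the Hessian of $b|_{\cM}$ is positive definite normal to $\cZ$. This function depends only on $(P,P')$ and is $O(n+1)$-invariant. So we may fix $X=x\wedge u$ and vary $Y=y\wedge v$ with velocity $\dot Y=y\wedge a+v\wedge a'$, where $a,a'\perp P'$. If $Y=\pm X$, then $[X,\dot Y]=\pm(v\wedge a-y\wedge a')$, which vanishes only for $\dot Y=0$. If $P\perp P'$, then $[X,\dot Y]=y\wedge Xa+v\wedge Xa'$. This vanishes only if $a,a'\perp P$, that is, only if the variation is tangent to the set of orthogonal pairs.

Near $\cZ$, it follows that $b\geq\delta|p|^2-C|q|^2$ for some $\delta,C>0$. We also have $\kappa_0=|q|^2(1+O(|p|+|q|))$. Now \eqref{eqn:oneill} gives the first inequality once $\cN$ and $s$ are small. After decreasing $\delta$, the second holds because $\kappa_0+b$ is positive on the compact set $\cG\setminus\cN$.
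\end{proof}

\section{The polynomial perturbation}\label{sec:pert}

Planes of type (ii) lie over the nowhere dense set $c=0$, while every point has a plane of type (i). In this section, we introduce the tensors which remove most of the latter.

\subsection{Definition of the metric}

For $(u,v)\in T_{(x,y)}M$, define linear forms $\Psi_1,\Psi_2$ on $\R^{n+1}$ by
$$\Psi_1(w)=\Theta(y\wedge Xy,\ x\wedge y\wedge w),\qquad\Psi_2(w)=\Theta(x\wedge Yx,\ x\wedge y\wedge w).$$
They depend linearly on $(u,v)$. Hence
\begin{align*}
h_s&=2c\,\big((2-3s)\Psi_2-\Psi_1\big)(u)-2sc^2\,\big(2\Psi_2-\Psi_1\big)(v),\\
k&=(2+c^2)\,|\Psi_1|^2
\end{align*}
are smooth symmetric two-tensors on $M$. For small $s$ and $t$, we consider the metric
\begin{equation}\label{eqn:metric}
g_{s,t}=g_s+t\,h_s+t^2k.
\end{equation}
It is invariant under the diagonal action of the stabilizer of $\Theta$. We define $\kappa_{s,t}$ as we did $\kappa_s$, using the curvature tensor of $g_{s,t}$ but the same map $\Phi_s$. So $\kappa_{s,t}(\sigma)$ is a smooth positive multiple of the $g_{s,t}$-sectional curvature of $\Phi_s\sigma$.

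If $P$ is a two-plane with unit bivector $V$, we set
$$\nu=\nu_\Theta(P)=\Theta(V,\ V\wedge\,\cdot\,).$$
This linear form on $\R^{n+1}$ vanishes on $P$ and does not depend on the sign of $V$. The following proposition contains everything we need about \eqref{eqn:metric}.

\begin{proposition}\label{prop:estimates}
There is a constant $C$ such that the following hold for all sufficiently small $s,t\geq0$.
\begin{enumerate}
\item Both $\kappa_{s,t}$ and $d\kappa_{s,t}$ vanish at every point of $\cZ_2$.
\item At every $z\in\cZ_1$, with $m=(1-c^2)(1+4c^2)$,
$$\kappa_{s,t}(z)\geq t^2|\nu|^2\big(\tfrac14+m-C(s+t)\big).$$
\item At every $z\in\cZ_1$,
$$|d\kappa_{s,t}(p,q)|\leq t|\nu|\Big(2\sqrt m\,|q|+C(s+t)|q|+C(s^2+t)|p|\Big).$$
\end{enumerate}
\end{proposition}

The factor $s^2$ in the last estimate is essential, because the curvature of $g_s$ grows only like $s^3|p|^2$ along $\cM$. The terms of $h_s$ containing $s$ were chosen to produce it. The tensor $k$ was chosen to produce the constant $\frac14$.

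\subsection{The perturbation along a torus of type (i)}

Fix a torus $\Sigma$ of type (i), with plane $P$ and unit bivector $V$. Let $e(\theta)$ parametrize the unit circle of $P$, with $e'=Ve$. Near $\Sigma$, we use the coordinates
$$x=\sqrt{1-|\xi|^2}\,e(\theta)+\xi,\qquad y=\sqrt{1-|\eta|^2}\,e(\varphi)+\eta,\qquad\xi,\eta\in P^\perp.$$
Dots denote the corresponding velocities, and the tensor indices $1,2$ refer to $\partial_\theta,\partial_\varphi$. Put $r=\varphi-\theta$, so that $c=\cos r$ on $\Sigma$. For every $g_s$, the normal space of $\Sigma$ is $P^\perp\oplus P^\perp$. On it we have the covectors
$$\nu_1(w,w')=\nu(w),\qquad\nu_2(w,w')=\nu(w'),$$
which are $g_0$-orthogonal and have $g_0$-length $|\nu|$.

On $T\Sigma$, we have $y\wedge Xy=\dot\theta V$ and $x\wedge Yx=\dot\varphi V$, and therefore
\begin{equation}\label{eqn:k}
\Psi_1=\dot\theta\sin r\ \nu,\qquad k=|\nu|^2(2+c^2)\sin^2r\ \dot\theta^2.
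\end{equation}
Write $\equiv$ for equality up to terms of order at least two in $(\xi,\eta,\dot\xi,\dot\eta)$. Then $x\wedge y\wedge u\equiv V\wedge a_1$ and $x\wedge y\wedge v\equiv V\wedge a_2$, where
$$a_1=\sin r\ \dot\xi+(c\xi-\eta)\dot\theta,\qquad a_2=\sin r\ \dot\eta+(\xi-c\eta)\dot\varphi.$$
Setting $\omega=2\dot\varphi-\dot\theta$, we obtain
\begin{equation}\label{eqn:h}
\tfrac12h_s\equiv c\,(\omega-3s\dot\varphi)\,\nu(a_1)-sc^2\omega\,\nu(a_2).
\end{equation}
In particular, $h_s$ vanishes on $T\Sigma$.

\begin{lemma}\label{lem:survive}
Every torus of type (ii), and every torus of type (i) with $\nu=0$, is a flat for $g_{s,t}$.
\end{lemma}

\begin{proof}
On the tangent bundle of a torus of type (ii), all three of $c$, $Xy$, and $Yx$ vanish. Each term of $h_s$ and $k$ contains at least two such factors, so Lemma \ref{lem:stay} applies. For type (i) with $\nu=0$, it applies by \eqref{eqn:h} and the vanishing of $\Psi_1$ in \eqref{eqn:k}.
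\end{proof}

Let $\II_{s,t}$ be the second fundamental form of $\Sigma$ for $g_{s,t}$. It vanishes at $t=0$. We let $\beta$ denote its $t$-derivative there, turned into a conormal-valued form using $g_s$.

\begin{lemma}\label{lem:beta}
We have $\beta_{ij}=A_{ij}\nu_1+B_{ij}\nu_2$, with the following coefficients.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c}
$ij$&$A_{ij}$&$B_{ij}$\\
\hline\hline
$11$&$3c^2-1$&$-c-s(3c^3-2c)$\\
\hline
$12$&$(1-s)(\frac32-4c^2)$&$c-s(\frac92c-5c^3)$\\
\hline
$22$&$4c^2-2-s(4c^2-3)$&$-s(8c^3-4c)$
\end{tabular}
\end{center}
\end{lemma}

\begin{proof}
For any metric $g$ and curve $\gamma$, the covector $g(\nabla_{\dot\gamma}\dot\gamma,\cdot)$ is the Euler--Lagrange expression of $\frac12g$. Take a curve in $\Sigma$ with $\dot\theta$ and $\dot\varphi$ constant. It is a $g_s$-geodesic, so $\beta(\dot\gamma,\dot\gamma)$ is the Euler--Lagrange expression of \eqref{eqn:h}. The $r$-derivatives of $c\sin r$ and $c^2\sin r$ are $2c^2-1$ and $3c^3-2c$. Hence the coefficients of $\nu_1$ and $\nu_2$ in $\beta(\dot\gamma,\dot\gamma)$ are, respectively,
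\begin{gather*}
(\omega-3s\dot\varphi)\big((2c^2-1)\dot r-c^2\dot\theta\big)+sc^2\omega\dot\varphi,\\
c\,(\omega-3s\dot\varphi)\dot\theta-s\omega\big((3c^3-2c)\dot r+c^3\dot\varphi\big).
\end{gather*}
Substituting $\omega=2\dot\varphi-\dot\theta$ and $\dot r=\dot\varphi-\dot\theta$ gives the table.
\end{proof}

Next, let $\nabla$ be the connection induced by $g_s$ on the conormal bundle of $\Sigma$, and put $D_j=\nabla_\theta\beta_{2j}-\nabla_\varphi\beta_{1j}$. For $N\in P^\perp\oplus P^\perp$, the Codazzi equation gives
\begin{equation}\label{eqn:codazzi}
R^{g_{s,t}}(\partial_\theta,\partial_\varphi,\partial_j,N)=t\,D_j(N)+O(t^2).
\end{equation}

\begin{lemma}\label{lem:D}
As $s\to0$,
\begin{align*}
D_1&=\sin r\,\Big(\big(-2c+O(s)\big)\nu_1+s(2c^2-1)\nu_2\Big)+O(s^2),\\
D_2&=\sin r\,\Big(sc\,\nu_1+\big(1+O(s)\big)\nu_2\Big)+O(s^2).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eqn:dual}, $g_s=g_0-2s\langle X,Y\rangle+O(s^2)$, where
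$$\langle X,Y\rangle=\langle x,y\rangle\langle u,v\rangle-\langle x,v\rangle\langle u,y\rangle.$$
Discard terms whose coefficients vanish to second order on $\Sigma$. Then $g_0$ has constant coefficients, and
$$\langle X,Y\rangle=\dot\theta\dot\varphi+\cos r\,\langle\dot\xi,\dot\eta\rangle+\sin r\,\big(\langle\eta,\dot\xi\rangle\dot\varphi-\langle\xi,\dot\eta\rangle\dot\theta\big).$$
Computing Christoffel symbols, we find, up to $O(s^2)$,
$$\nabla_\theta\nu_1=s\sin r\ \nu_2,\qquad\nabla_\varphi\nu_2=-s\sin r\ \nu_1,\qquad\nabla_\varphi\nu_1=\nabla_\theta\nu_2=0.$$
Also $\partial_\theta c=\sin r=-\partial_\varphi c$. With a prime denoting $d/dc$, it follows that, up to $O(s^2)$,
$$D_j=\sin r\,\Big(\big[(A_{1j}+A_{2j})'+sB_{1j}\big]\nu_1+\big[(B_{1j}+B_{2j})'+sA_{2j}\big]\nu_2\Big).$$
From Lemma \ref{lem:beta},
\begin{align*}
A_{11}+A_{12}&=\tfrac12-c^2+O(s),&B_{11}+B_{12}&=-s(\tfrac52c-2c^3),\\
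A_{12}+A_{22}&=-\tfrac12+\tfrac32s,&B_{12}+B_{22}&=c+O(s).
\end{align*}
Substitution gives both formulas.
\end{proof}

\section{Analysis of the curvature}\label{sec:analysis}

In this section, we prove Proposition \ref{prop:estimates} and deduce Theorem \ref{thm:main2}.

\begin{proof}[Proof of Proposition \ref{prop:estimates}]
The first statement follows from Lemmas \ref{lem:survive} and \ref{lem:critical}.

Before proving the other two, we explain why all error terms carry a factor of $|\nu|$. Let $\Theta$ vary in a closed ball centered at $0$. Let $F$ be either $\II_{s,t}$ or $d\kappa_{s,t}$, evaluated at $z\in\cZ_1$. It is smooth in $(s,t,\Theta,z)$. By Lemmas \ref{lem:survive} and \ref{lem:critical}, it vanishes for all $(s,t)$ whenever $\nu_\Theta(P)=0$. For fixed $P$, this condition defines a linear subspace, and the orthogonal projection of $\Theta$ to that subspace is $\Theta-V^\flat\otimes(V^\flat\wedge\nu)$. So $\Theta$ is at distance $|\nu|$ from it. By the mean value theorem and compactness, each $(s,t)$-derivative of $F$ is $O(|\nu|)$, uniformly in $z$. The remainders in Taylor expansions of $F$ in $(s,t)$ therefore carry the same factor. Note also that $F=0$ when $t=0$.

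\medskip

We now prove the second statement. By \eqref{eqn:k} and \eqref{eqn:h}, the metric induced on $\Sigma$ is the sum of a metric with constant coefficients and $t^2|\nu|^2(2+c^2)\sin^2r\,d\theta^2$. Up to $O(t^4|\nu|^4)$, its curvature component $R^\Sigma_{1221}$ is
$$-\tfrac12t^2|\nu|^2\,\partial_\varphi^2\big((2+c^2)\sin^2r\big)=t^2|\nu|^2(1+4c^2-8c^4).$$
At $s=0$, Lemma \ref{lem:beta} gives
\begin{align*}
|\beta_{12}|^2-\langle\beta_{11},\beta_{22}\rangle&=|\nu|^2\Big((\tfrac32-4c^2)^2+c^2-(3c^2-1)(4c^2-2)\Big)\\
&=|\nu|^2(\tfrac14-c^2+4c^4).
\end{align*}
The two polynomials in $c$ add up to $\frac54+3c^2-4c^4=\frac14+m$. Moreover, $\II_{s,t}$ differs from the $g_0$-dual of $t\beta|_{s=0}$ by $O(t(s+t)|\nu|)$. The Gauss equation now yields
$$\kappa_{s,t}(z)=(1-s^2)^2R^{g_{s,t}}_{1221}=t^2|\nu|^2\big(\tfrac14+m+O(s+t)\big).$$

\medskip

We turn to the third statement. Let $\ell_s\in T_z^\ast\cG$ be the $t$-derivative of $d\kappa_{s,t}$ at $t=0$. For $N_1,N_2\in P^\perp\oplus P^\perp$, consider the variation $\spn\{\partial_\theta+\epsilon N_1,\partial_\varphi+\epsilon N_2\}$. Its basis is $g_0$-orthonormal to first order in $\epsilon$. We have
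$$\Phi_s\partial_\theta=\partial_\theta+s\partial_\varphi,\qquad\Phi_s\partial_\varphi=s\partial_\theta+\partial_\varphi,$$
and $\Phi_s(w,w')=(w+scw',\,w'+scw)$ on $P^\perp\oplus P^\perp$. By \eqref{eqn:codazzi}, the value of $\ell_s$ on this variation is
\begin{equation}\label{eqn:ell}
2(1-s^2)\Big((sD_1+D_2)(\Phi_sN_1)-(D_1+sD_2)(\Phi_sN_2)\Big).
\end{equation}

The variation is tangent to $\cM$ exactly when $N_1=(w,0)$ and $N_2=(0,w')$. In this case, Lemma \ref{lem:D} gives
\begin{align*}
(sD_1+D_2)(w,scw)&=s\sin r\,(-2c+c+c)\,\nu(w)+O(s^2),\\
(D_1+sD_2)(scw',w')&=s\sin r\,\big(-2c^2+(2c^2-1)+1\big)\,\nu(w')+O(s^2).
\end{align*}
Both expressions are $O(s^2)$. In addition, $\ell_s$ vanishes on $T_z\cZ_1$, since $\kappa_{s,t}=O(t^2)$ on all of $\cZ_1$. Over the set $x\neq\pm y$, the submanifold $\cZ_1$ is a section of $\cM\to M$, given by $P=\spn\{x,y\}$. There, $T_z\cM$ is spanned by $T_z\cZ_1$ and the variations just considered. So $\ell_0$ and $\partial_s\ell_s|_{s=0}$ vanish on $T_z\cM$ for a dense set of $z\in\cZ_1$, and by continuity for all $z\in\cZ_1$. Taylor's theorem gives
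$$|d\kappa_{s,t}(p,0)|\leq Ct(s^2+t)|\nu||p|.$$

In particular, $\ell_0$ descends to $T_z\cG/T_z\cM$, so we can compute it on the variations \eqref{eqn:tilt}. Taking $N_1=(0,q_1)$ and $N_2=(q_2,0)$ in \eqref{eqn:ell}, we get
$$|\ell_0(q)|=2\,\big|\sin r\,\big(\nu(q_1)+2c\,\nu(q_2)\big)\big|\leq2\sqrt m\,|\nu||q|.$$
Since $d\kappa_{s,t}=t\ell_0+O(t(s+t)|\nu|)$, the third statement follows.
\end{proof}

\begin{proposition}\label{prop:nonneg}
Let $t=s^4$, with $s>0$ sufficiently small. Then $g_{s,t}$ is non-negatively curved. Its zero-curvature planes are precisely the planes of type (ii) and the planes of type (i) with $\nu=0$.
\end{proposition}

\begin{proof}
We use $C$ for constants independent of $s$. The function $\kappa_{s,t}-\kappa_s$ has $C^2$-norm at most $Cs^4$. By Proposition \ref{prop:lower}, $\kappa_{s,t}\geq\delta s^3-Cs^4>0$ outside $\cN$.

On $\cN$, we expand this difference in $(p,q)$. Since $\kappa_s$ and $d\kappa_s$ vanish along $\cZ$,
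$$\kappa_{s,t}(z,p,q)\geq\kappa_{s,t}(z)+d\kappa_{s,t}(p,q)+\tfrac{19}{20}|q|^2+\delta s^3|p|^2-Cs^4\big(|p|^2+|q|^2\big).$$
If $z\in\cZ_2$, the first two terms vanish, and the right side is positive unless $p=q=0$.

If $z\in\cZ_1$, set $\mu=t|\nu|$. Proposition \ref{prop:estimates} bounds the first two terms from below by
$$\big(\tfrac14+m-Cs\big)\mu^2-2\sqrt m\,\mu|q|-Cs\,\mu|q|-Cs^2\mu|p|.$$
We have $0\leq m\leq2$, as well as
$$2\sqrt m\,\mu|q|\leq\tfrac{13}{12}m\mu^2+\tfrac{12}{13}|q|^2,\qquad s^2\mu|p|\leq\sqrt s\,\big(\mu^2+s^3|p|^2\big).$$
Altogether,
$$\kappa_{s,t}(z,p,q)\geq\big(\tfrac1{12}-C\sqrt s\big)\mu^2+\big(\tfrac{19}{20}-\tfrac{12}{13}-Cs\big)|q|^2+\big(\delta-C\sqrt s\big)s^3|p|^2.$$
For small $s$, this is positive unless $\nu$, $p$, and $q$ all vanish. The remaining planes are fixed by $\Phi_s$, and they have zero curvature by Lemma \ref{lem:survive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
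We use the metric of Proposition \ref{prop:nonneg}, whose invariance was noted after \eqref{eqn:metric}. Suppose $f_\Theta(x,y)\neq0$. Then $c\neq0$, so there is no plane of type (ii) at $(x,y)$. Also $x\neq\pm y$, so the only plane of type (i) there has $P=\spn\{x,y\}$. Since
$$f_\Theta(x,y)=c^2(1-c^2)^2\,|\nu_\Theta(P)|^2,$$
that plane has $\nu\neq0$. Hence all sectional curvatures at $(x,y)$ are positive.

If $\nu_\Theta(P)\neq0$ for at least one $P$, then the analytic function $f_\Theta$ is not identically zero on the connected manifold $M$. Its zero set is then nowhere dense, and the metric is almost positively curved. In terms of the standard dual basis of $\R^{n+1}$, an example for every $n\geq2$ is
\begin{equation}\label{eqn:theta}
\Theta=(e^1\wedge e^2)\otimes(e^1\wedge e^2\wedge e^3),
\end{equation}
for which $\nu_\Theta(\spn\{e_1,e_2\})=e^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
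For odd $n\geq3$, identify $\R^{n+1}$ with $\mathbb{C}^{(n+1)/2}$, and let $\lambda\in S^1$ act by
$$(z_1,z_2,z_3,\dots)\mapsto(\lambda z_1,\lambda^2z_2,\lambda z_3,\dots),$$
with all omitted weights equal to $1$. The diagonal action on $M$ has no fixed points. Let $\Omega$ be the area form of the $z_2$-line, and set
$$\Theta=\re\big((dz_1\wedge d\bar z_2)\otimes(dz_1\wedge\Omega)\big).$$
The two factors have weights $-1$ and $1$, so $\Theta$ is invariant. If $e_1,e_2$ are the first two complex basis vectors and $V=e_1\wedge e_2$, then $\Theta(V,V\wedge ie_2)=1$. So the resulting invariant metric is almost positively curved. Subgroups of $S^1$ of odd order act freely and preserve orientation, which gives the second statement. For the last, \eqref{eqn:theta} is invariant under rotations of the first two coordinates.
\end{proof}

\section{Metrics far from positive curvature}\label{sec:circle}

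Theorem \ref{thm:main} follows from Corollary \ref{cor:sym} and the next proposition. The proof uses Synge's lemma \cite{Sy}: in an orientable even-dimensional manifold of positive curvature, every non-constant closed geodesic has a smooth variation through shorter closed curves. The same lemma underlies Klingenberg's injectivity radius estimate \cite{Kl}, but here no upper curvature bound on $g'$ is needed.

\begin{proposition}\label{prop:far}
Let $(N,g)$ be a closed orientable even-dimensional manifold of almost positive curvature, with an isometric circle action which has no fixed points. For every $L>1$, there is an almost positively curved metric $g_\epsilon$ on $N$ such that no metric $g'$ with $L^{-2}g_\epsilon\leq g'\leq L^2g_\epsilon$ has positive sectional curvature.
\end{proposition}

\begin{proof}
Denote the action by $\rho_a$, $a\in\R/2\pi\mathbb{Z}$, and its generator by $Z$. Put $\vartheta=g(Z,\cdot)/|Z|^2$, and write $g=g_H+|Z|^2\vartheta^2$. Let
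$$g_\epsilon=g_H+\frac{\epsilon^2|Z|^2}{\epsilon^2+|Z|^2}\,\vartheta^2.$$
This is the metric on the diagonal quotient of the product of $(N,g)$ with a circle of radius $\epsilon$. Horizontal planes in that product project injectively to $TN$. By \cite{On}, $g_\epsilon$ is therefore non-negatively curved, and positively curved wherever $g$ is.

The element $1\in\R/2\pi\mathbb{Z}$ generates a dense subgroup, so $\rho_1$ has no fixed points. Hence
$$d_0=\min_{x\in N}d_g(x,\rho_1x)>0.$$
Choose $\epsilon$ with $2\pi\epsilon L^2<d_0$.

For a Lipschitz loop $\gamma:[0,1]\to N$, set $I(\gamma)=\int_\gamma\vartheta$. We claim that if $I(\gamma)=1$, then $\gamma$ has $g_\epsilon$-length at least $d_0$. Indeed, let $a(\lambda)=\int_0^\lambda\vartheta(\dot\gamma)$. The curve $\lambda\mapsto\rho_{-a(\lambda)}\gamma(\lambda)$ joins $\gamma(0)$ to $\rho_{-1}\gamma(0)$. Its $g$-speed is $\sqrt{g_H(\dot\gamma)}$, which is at most the $g_\epsilon$-speed of $\gamma$. This proves the claim.

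Now suppose $L^{-2}g_\epsilon\leq g'\leq L^2g_\epsilon$, and minimize $g'$-length among Lipschitz loops with $I\geq1$. The orbits of the action belong to this class, since they have $I=2\pi$, and their $g'$-length is at most $2\pi\epsilon L$. A minimizing sequence of constant speed loops has a subsequence which converges uniformly, with weak-$\ast$ convergent derivatives. Under this convergence, $I$ is continuous and length is lower semicontinuous. So a minimizer $\gamma$ exists.

The $g_\epsilon$-length of $\gamma$ is at most $2\pi\epsilon L^2<d_0$. By the claim, $I(\gamma)>1$. By the continuity just noted, any shorter loop which is uniformly close enough to $\gamma$ would also have $I>1$, so there is no such loop. Thus $\gamma$ is a closed $g'$-geodesic which locally minimizes length. It is non-constant because $I(\gamma)\neq0$. By Synge's lemma, $g'$ does not have positive sectional curvature.
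\end{proof}

\end{document}
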